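\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\geo{\partial_\infty}
\def\F{\mathcal F}
\def\H{\mathcal H}
\def\id{\operatorname{id}}
\def\Isom{\operatorname{Isom}}
\def\<{\langle}
\def\>{\rangle}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conj}{Conjecture}
\newtheorem*{main}{Main Theorem}
\newtheorem*{corA}{Corollary A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\begin{document}
\title{Higher rank rigidity without periodic flats}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a locally compact CAT(0) space with cocompact isometry group in which
every geodesic lies in an $n$-flat, $n\geq2$. We prove that $X$ is a Riemannian
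symmetric space, a Euclidean building or a non-trivial product as soon as it
contains an $n$-flat none of whose limits bounds a flat half-space. This removes
periodicity from a theorem of Stadler and confirms Ballmann's Higher Rank
Rigidity Conjecture when there are no $(n+1)$-flats. For CAT(0) manifolds
satisfying the duality condition no special flat is needed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
A CAT(0) space has \emph{rank at least $n$} if each of its geodesics lies in an
$n$-flat. Let us call it \emph{rigid} if it is a Riemannian symmetric space, a
Euclidean building or a non-trivial metric product. Ballmann expects the rank
rigidity theorem for Hadamard manifolds \cite{B85,BS,EH} to extend as follows.

\begin{conj}[Higher Rank Rigidity]
A locally compact CAT(0) space of rank at least $2$ with a geometric group
action is rigid.
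\end{conj}

A flat is \emph{Morse} if it bounds no flat half-space, and \emph{periodic} if a
group of isometries of the space acts geometrically on it. Our point of
departure is the following result of Stadler.

\begin{thm}[{\cite[Main Theorem]{StII}}]\label{thm:StII}
A locally compact CAT(0) space of rank at least $n\geq2$ with a geometric group
action is rigid if it contains a periodic Morse $n$-flat.
\end{thm}

Stadler also proved rigidity for spaces of rank at least $n$ which have an
$(n-1)$-dimensional Tits boundary and a periodic $n$-flat \cite{StI}, and he
proved the conjecture for spaces without $3$-flats \cite{StIII}. For cocompact
spaces with the duality condition he showed that either the space is rigid or
the geodesic flow has a dense orbit modulo isometries, and he obtained rank
rigidity when the Tits boundary has a regular point \cite{StS}. Earlier,
Ontaneda and Ricks \cite{OR} had found a similar alternative for the factors of
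a space whose flats of generic dimension are top-dimensional.

Periodic flats enter \cite{StI,StII,StS} as a source of regular points at
infinity. They are not known to exist in general, and we do without them. Call a
flat $E\subset X$ \emph{uniformly Morse} if all pointed limits of images of $E$
under isometries of $X$ are Morse. By the half-space criterion of \cite{HKS},
these are the flats which are Morse quasiflats.

\begin{main}
Let $X$ be a locally compact CAT(0) space of rank at least $n\geq2$ whose
isometry group acts cocompactly. If $X$ contains a uniformly Morse $n$-flat,
then $X$ is rigid.
\end{main}

All limits of a periodic flat are isometric images of it, so the Main Theorem
contains Theorem~\ref{thm:StII}. In a cocompact space, a flat half-space of
dimension $n+1$ gives an $(n+1)$-flat in the limit. Thus flats of maximal
dimension are uniformly Morse, and we obtain:

\begin{corA}
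Let $X$ be a locally compact CAT(0) space with cocompact isometry group. If
every geodesic lies in an $n$-flat, $n\geq2$, and there is no $(n+1)$-flat, then
$X$ is rigid.
\end{corA}

For $n=2$ and geometric actions this is contained in \cite{StIII}. For $n\geq3$
it was known when $X$ has a periodic $n$-flat \cite{StI}.

Our second result assumes no special flat. Recall that $X$ satisfies the
\emph{duality condition} if the geodesics which are recurrent modulo $\Isom(X)$
are dense.

\begin{thmB}
Let $X$ be a CAT(0) space which is a topological manifold. Suppose that
$\Isom(X)$ acts cocompactly and that $X$ satisfies the duality condition. If
every complete geodesic bounds a flat half-plane, then $X$ is rigid.
\end{thmB}

For smooth metrics this is a case of the theorem of Eberlein and Heber
\cite{EH}. We do not prove the full conjecture. We need the uniformly Morse flat
to keep other flats from drifting away from it arbitrarily slowly, and we do not
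know how to produce such a flat from a geometric action.

\subsection{Strategy}
A set $A\subset\geo X$ is \emph{symmetric} if it contains both endpoints of a
complete geodesic whenever it contains one. Both proofs end with an appeal to:

\begin{thm}[{\cite[Theorem A]{StS}}]\label{thm:sym}
A locally compact, geodesically complete CAT(0) space with cocompact isometry
group is rigid if its ideal boundary contains a non-empty proper closed
symmetric subset.
\end{thm}

For a flat $E$ and a point $x$, the Busemann functions centered in $\geo E$
combine to a convex function $h_x$ on $\R^n$. We show that rigidity follows once
all the $h_x$ are affine on one common segment. Such a segment is incompressible
in the sense of Guralnik and Swenson \cite{GS}.

If there is no such segment, then limits of $E$ branch along many hyperplanes,
which we call walls. As in a building, a wall acts as a mirror on the other
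walls. Local compactness then forces two walls of one flat to meet at a rational
multiple of $\pi$. On the other hand, we can make a new wall cross given ones
while containing a prescribed direction. The rational angles leave only
countably many possibilities for it, which is a contradiction. The idea of
playing crossing walls against local compactness comes from \cite{StI}, where
the flat is periodic.

\subsection{Organization}
Section~\ref{sec:pre} introduces the functions $h_x$. In
Section~\ref{sec:charts} we turn the rank assumption into a family of
retractions and derive the criterion for rigidity. Section~\ref{sec:walls}
treats walls and their angles. Section~\ref{sec:final} contains the proofs of
the Main Theorem and of Theorem B.

\section{Preliminaries}\label{sec:pre}

\subsection{Flats and limits}
Our references are \cite{Ba,BH}. Throughout, $X$ is a locally compact CAT(0)
space of rank at least $n\geq2$ with cocompact isometry group. It is proper and
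geodesically complete. Distances are written $|x,y|$. A \emph{line} is a
complete geodesic $c$, and it is \emph{asymptotic} to $c(+\infty)$.

A $k$-flat is an isometric embedding $F:\R^k\to X$, often identified with its
image. Its \emph{translates} are the flats $F(\cdot+p)$. We write $F[v]$ for the
ideal endpoint of $t\mapsto F(tv)$, $P(F)$ for the parallel set of $F$, and
$P_F(B)$ for the parallel set of $F(B)$ when $B\subset\R^k$ is a linear
subspace. To take a \emph{limit} of flats $F_j$, together with any accompanying
data, means to move the points $F_j(0)$ into a compact set by isometries and to
pass to a convergent subsequence.

We use the following standard facts.
\begin{itemize}
\item[(S1)] The sum of the Busemann functions of the two ends of a line $c$
attains its minimum exactly on $P(c)$.
\item[(S2)] The slope of a Busemann function of $\eta$ along a ray to $\zeta$
tends to $-\cos\angle(\eta,\zeta)$. The Tits angle $\angle$ is lower
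semicontinuous.
\item[(S3)] The nearest point projection to a closed convex set $Q$ does not
increase Busemann functions centered in $\geo Q$.
\item[(S4)] If $\xi_j\to c(+\infty)$, then, along a subsequence, there are lines
$c_j\to c$ asymptotic to $\xi_j$.
\end{itemize}

\subsection{Busemann functions along a flat}
For a $k$-flat $F$, a point $x\in X$ and $v\in\R^k$ put
\[h_x(v)=h^F_x(v)=\lim_{t\to\infty}|v|\,\big(|x,F(tv)|-t|v|\big).\]
For a unit vector $v$, the function $x\mapsto h_x(v)$ is the Busemann function
of $F[v]$ which vanishes at $F(0)$. Thus $h_{F(w)}(v)=-\<w,v\>$, and $h^F_x(v)$
is continuous in $(F,x,v)$. We denote by $h'_x(v;z)$ the one-sided derivative of
$h_x$ at $v$ in the direction $z$.

\begin{lem}\label{lem:h}
\begin{enumerate}
\item $h_x$ is convex and positively homogeneous, and $h_x-h_y$ is
$|x,y|$-Lipschitz.
\item $x\in P_F(B)$ if and only if $h_x$ is linear on $B$. In this case
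$h_x(z+b)=h_x(z)+h_x(b)$ for all $z\in\R^k$ and $b\in B$.
\item If $w\in\R^k$ satisfies $|x,F(w')|\geq|w-w'|$ for all $w'$, then
$h_x\geq-\<w,\cdot\>$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $g_x(w)=\frac12(|x,F(w)|^2-|w|^2)$ is convex by the CAT(0)
inequality, and $g_x(tv)/t\to h_x(v)$. Reshetnyak's quadruple inequality
\[|x,p|^2-|y,p|^2-|x,q|^2+|y,q|^2\leq2\,|x,y|\,|p,q|\]
says that $g_x-g_y$ is $|x,y|$-Lipschitz. This gives (1). By (S1),
$x\in P_F(\R v)$ is equivalent to $h_x(v)+h_x(-v)=0$. Since $P_F(B)$ is the
intersection of the $P_F(\R v)$ with $v\in B$, (2) follows by sublinearity.
Part (3) is immediate.
\end{proof}

Call $v\neq0$ \emph{generic} for $F$ if all $h_x$ are differentiable at $v$. By
(1) it suffices to test countably many $x$, so almost every $v$ is generic. For
such $v$, the map
\[\beta_v:X\to\R^k,\qquad\beta_v(x)=-\nabla h_x(v),\]
is $1$-Lipschitz and satisfies $\beta_v\circ F=\id$. Moreover,
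\begin{equation}\label{eq:gen}
P_F(\R v)=P(F)\qquad\text{for generic }v,
\end{equation}
because $h_x=h'_x(v;\cdot)$ for $x\in P_F(\R v)$.

\subsection{Limits along a ray}
Fix $\xi\in\geo X$. Let $\Phi^t$ move each point by the distance $t$ towards
$\xi$. Choose $t_j\to\infty$ and isometries $\gamma_j$ such that the
$1$-Lipschitz maps $\gamma_j\Phi^{t_j}$ converge to a map $\iota:X\to X$. If $c$
is a line asymptotic to $\xi$, then $\iota$ embeds $P(c)$ isometrically, and
$\iota(X)\subset P(\iota c)$. This is a concrete form of Leeb's space of strong
asymptote classes \cite{Leeb}.

\begin{lem}\label{lem:iota}
If $F[\theta]=\xi$ and $|\theta|=1$, then $\iota F$ is a limit of translates of
$F$, and $h^{\iota F}_{\iota x}=(h^F_x)'(\theta;\cdot)$ for all $x\in X$.
\end{lem}

\begin{proof}
We have $\iota F=\lim\gamma_jF(\cdot+t_j\theta)$. So
$g:=h^{\iota F}_{\iota x}$ is the limit of the functions
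$g_t=h_{\Phi^tx}+t\<\theta,\cdot\>$ for $t=t_j$. The difference
$h_{\Phi^tx}-h_x$ is homogeneous, $t$-Lipschitz and equal to $-t$ at $\theta$.
Comparing its value at $z$ with its values at $0$ and at $s\theta$,
$s\to\infty$, we get
\[-t|z|\leq h_{\Phi^tx}(z)-h_x(z)\leq-t\<\theta,z\>.\]
Hence $g_t\leq h_x$, and the two functions agree to first order at $\theta$. A
sublinear function dominates its directional derivatives, so
$h'_x(\theta;\cdot)\leq g\leq h_x$. Finally $g$ is linear on $\R\theta$, whence
\[g(z)=g(z+s\theta)-sg(\theta)\leq h_x(z+s\theta)-sh_x(\theta)
\longrightarrow h'_x(\theta;z)\qquad(s\to\infty).\qedhere\]
\end{proof}

For two $n$-flats $F,G$ we consider the convex $2$-Lipschitz function
\[f(w)=|G(w),F(w)|.\]
If $f$ is bounded on one ray of direction $v$, then it is non-increasing on all
of them, and we say that $f$ is \emph{bounded along $v$}.

\begin{lem}\label{lem:sector}
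If $f$ is bounded along $v$ and along $v'$, then $h^F_x$ is affine on the
segment $[v,v']$ for every $x\in G$.
\end{lem}

\begin{proof}
For dependent $v,v'$ use Lemma~\ref{lem:h}(2). Otherwise $F[z]=G[z]$ for
$z\in[v,v']$, so $h^F_{G(w)}(z)=-\<w,z\>+a(z)$ with $a$ independent of $w$. Take
$\iota$ for an interior direction of the segment. On the plane spanned by $v$
and $v'$, the flats $\iota F$ and $\iota G$ are parallel. So
$h^{\iota F}_{\iota G(0)}$ is linear on this plane, and it equals $a$ on
$[v,v']$.
\end{proof}

\begin{dfn}
$G$ is \emph{$v$-aligned} with $F$ if $|G(w),F(w')|\geq|w-w'|$ and
$h^F_{G(w)}(v)=-\<w,v\>$ for all $w,w'$.
\end{dfn}

This condition is closed in $(F,G,v)$. It implies that $f$ is non-increasing
along $v$, and that
\begin{equation}\label{eq:align}
f(w)\leq2\,|G(w),F|,\qquad\beta_v\circ G=\id\ \text{ if $v$ is generic for }F.
\end{equation}

\subsection{Morse flats}
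A flat $F$ is Morse exactly if the cross section of $P(F)$ is compact. This is
an open condition on $F$.

\begin{lem}\label{lem:affine}
If a Busemann function of $\zeta$ is affine on a Morse flat $F$, then
$\zeta\in\geo F$.
\end{lem}

\begin{proof}
Let $c$ be a line in $F$ through $F(0)$. The rays from $c$ to $\zeta$ make
constant, supplementary angles with the two directions of $c$. So they lie in
$c$ or sweep out a flat half-plane. Thus the ray from $F(0)$ to $\zeta$ lies in
every such $P(c)$, hence in $P(F)$.
\end{proof}

Suppose that $X$ contains a uniformly Morse $n$-flat. The limits of its
translates form a set which is compact modulo $\Isom(X)$. In this set we fix a
minimal non-empty closed subset $\H$ invariant under isometries and
translations. By compactness there is $R_0$ such that $P(E)$ lies in the closed
$R_0$-neighborhood of $E$ for all $E\in\H$. By minimality, for $E,E_0\in\H$ and
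every neighborhood $U$ of $E_0$, the set of $p$ with
$E(\cdot+p)\in\Isom(X)\,U$ is coarsely dense in $\R^n$.

\section{Charts}\label{sec:charts}

\subsection{Good points}
Consider $1$-Lipschitz maps $\beta:X\to\R^n$ such that $-\<\beta,\theta\>$ is a
Busemann function of $\xi$ for some unit vector $\theta$. We call $\xi$
\emph{good} if one such map is isometric on every flat $F$ with $\xi\in\geo F$.

\begin{lem}\label{lem:good}
Let $E\in\H$ and let $\theta$ be a generic unit vector. Then $E[\theta]$ is
good, and for the flow towards this point,
\[\lim_{t\to\infty}|\Phi^tx,E(\beta_\theta(x)+t\theta)|\leq R_0
\qquad\text{for all }x\in X.\]
Moreover, good points are dense in $\geo X$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:iota}, $h^{\iota E}_{\iota x}=-\<\beta_\theta(x),\cdot\>$ is
linear. So $\iota x$ lies in $P(\iota E)=\R^n\times Z$ and has first coordinate
$\beta_\theta(x)$. This gives the estimate. Since $Z$ is compact, flats in
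$\R^n\times Z$ project isometrically to $\R^n$. Hence $E[\theta]$ is good.

Density is proved as in \cite[Section 2.9]{StII}. Let $\omega\in\geo X$ have
Busemann function $b$. Choose a direction at which the recession function of
$b\circ E$ is differentiable, and take a limit $(E',\omega')$ of $(E,\omega)$
along it. The Busemann functions of $\omega'$ are affine on $E'$, so
$\omega'=E'[z]$ for some $z$ by Lemma~\ref{lem:affine}. By (S2),
$\eta=E[-z]$ satisfies $\angle(\omega,\eta)=\pi$.

Given $\zeta\in\geo X$, choose isometries with $g_jo\to\zeta$ and
$g_j^{-1}o\to\omega$ for some $\omega$. If $\angle(\omega,\eta)=\pi$, then
$g_j\eta\to\zeta$. This is $\pi$-convergence \cite[Lemma 19]{PS}, whose proof
applies to arbitrary isometries. So $\Isom(X)\,\geo E$ is dense.
\end{proof}

\emph{In the rest of this section we assume only that good points are dense.}

\subsection{Charts for flats}
Let $\F$ be the closure of the set of $n$-flats which have a good ideal point.
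It is invariant under isometries and reparametrizations.

\begin{dfn}
A \emph{chart} at $\xi$ is a pair $(\beta,\theta)$ as above such that every line
asymptotic to $\xi$ lies in a flat $G\in\F$ with $\beta\circ G=\id$.
\end{dfn}

Since every line lies in an $n$-flat, there is a chart at each good point. By
(S4), pointwise limits of charts are charts. If a chart satisfies
$\beta\circ F=\id$ for a flat $F$, then $-\beta(x)$ is a subgradient of $h^F_x$
at $\theta$, by Lemma~\ref{lem:h}(3).

\begin{prop}\label{prop:chart}
Let $F\in\F$, $|\theta|=1$ and $z\in\R^n$. There is a chart $(\beta,\theta)$ at
$F[\theta]$ with $\beta\circ F=\id$ and $\<\beta(x),z\>=-h'_x(\theta;z)$ for all
$x$.
\end{prop}

\begin{proof}
First let $\theta$ be generic. We claim that $(\beta_\theta,\theta)$ is a chart.
It suffices to find any chart $(\beta,\theta)$ with $\beta\circ F=\id$, since
the subgradient at $\theta$ is unique.

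Suppose that $F$ has a good ideal point. Then the cross section of $P(F)$
contains no line. By \eqref{eq:gen}, $F$ is the only $n$-flat containing
$c=F(\R\theta)$. Approximate $c$ by lines asymptotic to good points. The
$n$-flats containing these lines converge to $F$ as sets. So their charts,
composed with suitable isometries of $\R^n$, subconverge to a chart as required.
For general $F\in\F$, approximate $F$ by flats with good ideal points and
$\theta$ by vectors generic for them, and pass to the limit again.

For arbitrary $\theta$, choose generic vectors
$v_j=\theta+\epsilon_jz+o(\epsilon_j)$ with $\epsilon_j\downarrow0$, and let
$\beta$ be a sublimit of the $\beta_{v_j}$. By convexity,
$\<\nabla h_x(v_j),v_j-\theta\>\geq h'_x(\theta;v_j-\theta)$. So
$-\<\beta(x),z\>\geq h'_x(\theta;z)$. The reverse inequality holds for every
subgradient.
\end{proof}

\begin{cor}\label{cor:persp}
Let $G\in\F$, let $\theta\perp u$ be unit vectors, and take $\iota$ for
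$\xi=G[\theta]$. Every line asymptotic to $\xi$ lies in a flat $G'\in\F$ with
$G'[\theta]=\xi$ and $(\iota G')[u]=(\iota G)[u]$.
\end{cor}

\begin{proof}
Use the chart for $z=u$. By Lemma~\ref{lem:iota}, the Busemann function of
$(\iota G)[u]$ decreases with unit speed along $s\mapsto\iota G'(su)$.
\end{proof}

\subsection{Incompressible segments}
A segment in $\R^n$ with linearly independent endpoints is \emph{incompressible}
for $F$ if all $h^F_x$ are affine on it.

\begin{prop}\label{prop:rigid}
If a Morse flat $F\in\F$ has an incompressible segment, then $X$ is rigid.
\end{prop}

\begin{proof}
For $r>0$ let $A_r$ be the set of points $G[\theta]$, with $G\in\F$ and
$|\theta|=1$, such that $J=[\theta-ru,\theta+ru]$ is incompressible for $G$ for
some unit vector $u\perp\theta$. Fix $r$ with $A_r\neq\emptyset$.

Given such data, let $(\beta,\theta)$ be a chart with $\beta\circ G=\id$. Then
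$h^G_x=-\<\beta(x),\cdot\>$ on $J$. So every flat $G'$ with
$\beta\circ G'=\id$ satisfies $h^{G'}=h^G$ on $J$. Thus we may choose $G$ to
contain any given line asymptotic to $G[\theta]$. In particular $G$ can be taken
through a fixed base point, which shows that $A_r$ is closed.

To see that $A_r$ is symmetric, it is now enough to show that $-J$ is
incompressible for $G$. Let $x\in X$. A chart at $G[-\theta]$ gives a flat $G'$
through $x$ which is $(-\theta)$-aligned with $G$. Fix an interior point
$z\neq\theta$ of $J$ and put $y_s=G'(-sz)$ for $s\geq0$. The function
\[z'\longmapsto h^G_{y_s}(z')-s\<z,z'\>\]
is affine on $J$, and non-negative by Lemma~\ref{lem:h}(3). At $z'=z$ it is
bounded above independently of $s$, because Busemann functions are
$1$-Lipschitz. Hence it is bounded on all of $J$, independently of $s$. By (S2),
the point $\zeta=G'[-z]$ satisfies $\angle(\zeta,G[z'])=\angle(-z,z')$ for
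$z'\in J$. Also $\angle(\zeta,G[-\theta])=\angle(z,\theta)$.

Choose $z'\in J$ such that $\theta$ lies strictly between $z$ and $z'$. Then the
two angles add up to $\angle(G[z'],G[-\theta])<\pi$. So $\zeta$ lies on the
unique Tits geodesic between these two points, and $\zeta=G[-z]$. By
Lemma~\ref{lem:sector} and continuity, $h^G_x$ is affine on $-J$.

If $A_r\neq\geo X$, then Theorem~\ref{thm:sym} applies. Suppose $A_r=\geo X$.
For generic $\theta$, the only $n$-flat containing $F(\R\theta)$ is $F$. So
$\theta$ is the midpoint of a segment $J$ as above which is incompressible for
$F$. By continuity this holds for all unit vectors $\theta$. Take a dense
sequence $(x_i)$ in $X$ and a convergent sum $h=\sum c_ih^F_{x_i}$ with $c_i>0$.
No ray in the graph of $h$ is an extreme ray of its epigraph. So this closed
convex cone contains a line, that is, $h(z)+h(-z)=0$ for some $z\neq0$. Then
every $x_i$ lies in $P_F(\R z)$. Hence $X=P_F(\R z)$ splits off a line, and the
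splitting is non-trivial since $n\geq2$.
\end{proof}

\section{Walls}\label{sec:walls}

In this section $E\in\H$. By Lemma~\ref{lem:good}, the results of
Section~\ref{sec:charts} apply and $\H\subset\F$.

\subsection{Singular subspaces}
A linear subspace $B\subset\R^n$ is \emph{singular} for $E$ if
$P_E(B)\neq P(E)$. A singular hyperplane is a \emph{wall}.

\begin{lem}\label{lem:flat}
Let $x\in P_E(B)$ and $v\neq0$. There is a flat $G\in\F$ through $x$ which lies
in $P_E(B)$, is $v$-aligned with $E$, and for which $f(w)=|G(w),E(w)|$ is
constant along $B$.

For every flat $G$ through $x$ which is $v$-aligned with $E$, the following
hold.
\begin{enumerate}
\item If $v$ is generic, then $\lim_{t\to\infty}f(w+tv)\leq R_0$ for all $w$.
\item If $h_x$ is not affine on $[v,v']$, then $f$ is unbounded along $v'$.
\end{enumerate}
\end{lem}

\begin{proof}
If $B=0$, use a chart at $E[v]$. Otherwise choose a unit vector $\theta\in B$
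which is generic for the flat $E|_B$, and take the chart of
Proposition~\ref{prop:chart} with $z=v$. Let $G\in\F$ satisfy
$\beta\circ G=\id$ and contain the line through $x$ parallel to $E(\R\theta)$.
By \eqref{eq:gen}, $G\subset P_E(\R\theta)=P_E(B)$. For $y\in P_E(B)$ we have
$h_y=h'_y(\theta;\cdot)$, so $h_y$ agrees with $-\<\beta(y),\cdot\>$ at $v$. It
also does so on $B$, where it is linear and dominates this function. Hence $G$
is $v$-aligned, and $b$-aligned for all $b\in B\setminus\{0\}$.

Part (1) follows from \eqref{eq:align} and Lemma~\ref{lem:good}. Part (2) is
Lemma~\ref{lem:sector}.
\end{proof}

By (2) and \eqref{eq:align}, if $B$ is singular, then $P_E(B)$ contains points
arbitrarily far from $E$. Thus $B$ is singular exactly if $P_E(B)$ contains a
point at distance more than $R_0$ from $E$. In particular, \emph{a singular
subspace $B$ remains singular in every limit of translates along $B$.}

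\begin{lem}\label{lem:edge}
Let $W=\nu^\perp$ be a hyperplane, $|\nu|=1$, and let $\theta\in W$ be generic
for $E|_W$. If some $h_x$ is not differentiable at $\theta$, then $W$ is a wall.
\end{lem}

\begin{proof}
We may assume $|\theta|=1$. The function
$e(y)=h'_y(\theta;\nu)+h'_y(\theta;-\nu)$ is positive at $x$ and vanishes on
$P(E)$. Take $\iota$ for $E[\theta]$. Then $e=(b_++b_-)\circ\iota$, where
$b_\pm$ are Busemann functions of $(\iota E)[\pm\nu]$.

By Corollary~\ref{cor:persp} there is $G\in\F$ with $G[\theta]=E[\theta]$,
$G(w)=x$ for some $w$, and $(\iota G)[\nu]=(\iota E)[\nu]$. The convex function
$b_++b_-$ is bounded on the line $s\mapsto\iota G(w+s\nu)$ as $s\to+\infty$. If
it were also bounded as $s\to-\infty$, this line would be parallel to
$\iota E(\R\nu)$, and $e(x)$ would vanish. So it is unbounded on rays to
$(\iota G)[-\nu]$.

Apply Corollary~\ref{cor:persp} again, to $G$, $u=-\nu$ and the line
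$E(\R\theta)$. We obtain a flat $G'\subset P_E(\R\theta)=P_E(W)$ on which $e$ is
unbounded.
\end{proof}

\subsection{Reflections}
\begin{lem}\label{lem:tripod}
Let $W=\nu^\perp$ be a wall of $E$, $|\nu|=1$, and let $r$ be the reflection in
$W$. After replacing $E$ by a translate, there are flats $E^\pm\subset P_E(W)$,
with $E^+\in\F$, such that
\begin{align*}
h^{E^\pm}(z)&=h^E(z)&&\text{for }\pm\<z,\nu\>\geq0,\\
h^{E^+}(z)&=h^{E^-}(rz)&&\text{for }\<z,\nu\>\leq0.
\end{align*}
The same then holds for all further translates along $W$.
\end{lem}

\begin{proof}
Write $P_E(W)=W\times Y$, and let $\ell(t)=E(t\nu)$, a line in $Y$.
Lemma~\ref{lem:flat}, applied to $v=\nu$ and a point of $P_E(W)\setminus P(E)$,
gives $E^+=W\times\lambda^+$. Here $\lambda^+$ is a line in $Y$ asymptotic to
$\ell(+\infty)$, and the distance to $\ell$ is unbounded towards its other end
$\zeta$. We claim that $\zeta$ and $\ell(-\infty)$ are joined by a line in $Y$.

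Let $b$ be a Busemann function of $\zeta$. On $E$ it is constant along $W$, so
it becomes affine in a limit along $-\nu$. By Lemma~\ref{lem:affine}, the slope
of $\tau\mapsto b(\ell(-\tau))$ tends to $\pm1$. The limit is $+1$, since
$\zeta\neq\ell(-\infty)$.

Let $\sigma_s$ be the ray from $y_s=\lambda^+(-s)$ to $\ell(-\infty)$. Its
distance to $\ell$ decreases to a value at most $R_0$, as one sees in a limit
along $-\nu$. For large $s$, let $z_s\in\sigma_s$ have distance $R_0+1$ from
$\ell$, with foot point $\ell(-t_s)$. If $t_s$ is bounded above along a sequence
$s\to\infty$, then these rays meet a fixed compact set and subconverge to the
desired line.

Otherwise take a limit $E'$ of the translates $E(\cdot-t_s\nu)$, and put
$\ell'(t)=E'(t\nu)$. The rays $\sigma_s$ converge to a line $\sigma$ in the
cross section of $P_{E'}(W)$ with one end $\ell'(-\infty)$. The convex function
$\tau\mapsto|y_s,\ell(-\tau)|$ has slope close to $1$ at a fixed large $\tau$
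once $s$ is large, hence also at all larger $\tau$. So $y_s$ converges to
$\ell'(+\infty)$. Thus $\sigma$ is parallel to $\ell'$ at distance $R_0+1$,
which contradicts the choice of $R_0$. This proves the claim.

Let $\lambda^-$ be a line from $\ell(-\infty)$ to $\zeta$, and let
$E^-=W\times\lambda^-$, parametrized so that $h^{E^-}(-\nu)=h^E(-\nu)$. The
functions $h^{E^+}(-\nu)$ and $h^{E^-}(\nu)$ are both Busemann functions of
$\zeta$. Translating all three flats by $t\nu$ changes their difference by
$-2t$, so we can make them equal. The asserted identities now hold on $P_E(W)$
by Lemma~\ref{lem:h}(2). Each compares multiples of Busemann functions of one
ideal point, so they hold on $X$.
\end{proof}

We now describe branching near the origin of a flat in a way which can be
transported with no loss in the constants.

\begin{dfn}
Let $F$ be an $n$-flat, let $\theta\perp u$ be unit vectors, and put
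$\phi_z(x)=(h^F_x)'(\theta;z)$. We say that $F$ has a \emph{$C$-branch} at
$(\theta,u)$ if there are $G\in\F$ with $G[\theta]=F[\theta]$ and a function
$\psi(x)=(h^G_x)'(\theta;u)+\mathrm{const}$ such that
\begin{enumerate}
\item[(a)] $\psi+\phi_u\geq-C$ and $\psi+\phi_{-u}\geq-C$ on $X$;
\item[(b)] some point $x$ satisfies $\psi(x)\leq C$ and $\phi_z(x)\leq C$ for
all unit vectors $z\perp\theta$.
\end{enumerate}
\end{dfn}

This property of $F$ depends only on the functions $h^F_x$ near $\theta$.

\begin{lem}\label{lem:flip}
If $F$ has a $C$-branch at $(\theta,u)$, then $G$ and $x$ can be chosen in
$Q=P_F(\R\theta)$, and $F$ has a $C$-branch at $(-\theta,u)$.
\end{lem}

\begin{proof}
Take $\iota$ for $F[\theta]$. By Lemma~\ref{lem:iota}, $\psi$ and $\phi_z$ are
the pull-backs under $\iota$ of Busemann functions of $(\iota G)[u]$ and
$(\iota F)[z]$. By Corollary~\ref{cor:persp} we may assume
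$G\supset F(\R\theta)$. Then all these ideal points lie in the boundary of the
closed convex set $\iota(Q)$. So, by (S3), for each $y\in X$ there is a point of
$Q$ at which $\psi$ and all $\phi_z$ are at most as large as at $y$. Thus $x$
can be taken in $Q$, and (a) holds on $X$ as soon as it holds on $Q$.

On $Q$ we have $\phi_z=h^F(z)$ and $\psi=h^G(u)+\mathrm{const}$. Hence the
functions defined at $-\theta$ by the same $G$ and the same constant agree with
these on $Q$. They satisfy (b), and they satisfy (a) on $Q$. The first
paragraph, applied at $-\theta$, gives (a) on $X$.
\end{proof}

\begin{prop}\label{prop:angle}
The angle between two walls of $E$ is a rational multiple of $\pi$.
\end{prop}

\begin{proof}
Let $W_i=\nu_i^\perp$, $i=1,2$, be distinct walls with reflections $r_i$. After
a translation, Lemma~\ref{lem:tripod} holds for both, with flats $E_i^\pm$. Let
$\Pi$ be the plane spanned by $\nu_1$ and $\nu_2$.

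For a unit vector $\theta\in\Pi\cap W_2$ and $C$ large, $E$ has a $C$-branch at
$(\theta,-\nu_2)$ with $G=E_2^+$. Indeed, (a) follows from (S1), applied to the
lines $\iota E_2^\pm(\R\nu_2)$, and (b) holds at $E(0)$. Let $\Theta$ be the set
of unit vectors $\theta\in\Pi$ such that $E$ has a $C$-branch at $(\theta,u)$
for some $u\in\Pi$. By Lemma~\ref{lem:flip}, $\Theta=-\Theta$.

We claim that $\Theta$ is invariant under $r=r_i$. It suffices to consider
$\theta\in\Theta$ with $\<\theta,\nu_i\>>0$. Using Lemmas~\ref{lem:tripod}
and~\ref{lem:flip} in turn, we find $C$-branches of
\[E_i^+\text{ at }(\theta,u),\quad E_i^+\text{ at }(-\theta,u),\quad
E_i^-\circ r\text{ at }(-\theta,u),\quad E_i^-\circ r\text{ at }(\theta,u),\]
and finally of $E\circ r$ at $(\theta,u)$. So $E$ has one at $(r\theta,ru)$.

It remains to show that $\Theta$ is finite, for then the rotation $r_1r_2$ has
finite order. The closed convex set $K=\{x:h_x\leq C|\cdot|\}$ is bounded.
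Otherwise it would contain a ray from $E(0)$, on which $h_x\leq0$ by convexity
and hence $h_x=0$. This ray would lie in the cross section of $P(E)$.

For $\theta\in\Theta$ choose $x\in P_E(\R\theta)$ as in (b). Moving $x$ parallel
to $\theta$, we can arrange $h_x(\theta)=0$, and then $x\in K$. Now move $x$ by
the distance $2C+1$ towards $G[u]$. We reach a point $y$ with
$\psi(y)\leq-C-1$, so (a) gives
\[h'_y(\theta;u)+h'_y(\theta;-u)\geq2.\]
These points $y$ range over a bounded set. If $\Theta$ were infinite, then
infinitely many of them would lie within $\frac12$ of one point $y_0$. By
Lemma~\ref{lem:h}(1), $h_{y_0}|_\Pi$ would be the support function of a compact
convex planar set with infinitely many edges of length at least $1$. This is
impossible.
\end{proof}

\section{Morse flats and higher rank}\label{sec:final}

\subsection{Producing walls}
Put $R=2R_0+1$. We will use the following consequence of \eqref{eq:align}.
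Suppose that $E'\in\H$ and $G'$ are limits of translates of an aligned pair of
flats, that $f'(w)=|G'(w),E'(w)|$ is bounded on a subspace $B$, and that
$f'(0)=R$. Then $G'(0)\in P_{E'}(B)$ has distance more than $R_0$ from $E'$, so
$B$ is singular for $E'$.

\begin{lem}\label{lem:ball}
Let $E\in\H$, $x\in P_E(B)$ and $z\notin B$. Suppose that $h_x$ is not affine in
any neighborhood of $z$. Then there are a unit vector $\nu\perp B+\R z$ and
points $p_j\in\R^n$ such that, for any choice of $b_j\in B$, the hyperplane
$\nu^\perp$ is a wall of every limit of the flats $E(\cdot+p_j+b_j)$.
\end{lem}

\begin{proof}
Choose $v_j,v_j'\to z$, with $v_j$ generic, such that $h_x$ is not affine on
$[v_j,v_j']$. Let $G_j$ and $f_j$ be given by Lemma~\ref{lem:flat} for $v_j$.
The closed convex set $C_j=\{f_j\leq R\}$ is invariant under $B$ and under
$\R_+v_j$. It contains arbitrarily large balls, but no ray of direction $v_j'$.

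Slide a ball of radius $j$ inside $C_j$ as far as possible in the direction
$v_j'$. It then touches $\partial C_j$ at a point $p_j$ whose outer normal
$\nu_j$ satisfies $\<\nu_j,v_j'\>\geq0$. The tangent hyperplane of the ball
supports $C_j$ there, so $\nu_j\perp B$ and $\<\nu_j,v_j\>\leq0$. Pass to a
subsequence with $\nu_j\to\nu$. Then $\nu\perp B+\R z$. Any limit of
$f_j(\cdot+p_j+b_j)$ equals $R$ at $0$ and is at most $R$ on $\nu^\perp$.
\end{proof}

The next lemma is the only place where the minimality of $\H$ is used.

\begin{lem}\label{lem:cross}
Suppose that $E_0\in\H$ has no incompressible segment. Let $E\in\H$, let
$A\neq0$ be a subspace, and let $v\notin A$ be a unit vector. Then there are a
limit $E'$ of translates of $E$ along $A$ and a hyperplane $A'$ of $A$ such that
$A'+\R v$ is singular for $E'$.
\end{lem}

\begin{proof}
Fix a unit vector $u\in A$ and a large integer $k$, and put $\delta=1/k$. Choose
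a unit vector $v^*$ generic for $E_0$ with $|v^*-v|<\delta$. Choose $x$ such
that $h^{E_0}_x$ is not affine on $[v^*,v^*+\delta u]$. By minimality there are
isometries $\gamma_j$ and points $q_j$ with
\[\gamma_jE(\cdot+q_j)\to E_0,\qquad|q_j|\to\infty,\qquad
v_j:=-q_j/|q_j|\to v^*.\]
Let $G_j$ be a flat through $\gamma_j^{-1}x$ which is $v_j$-aligned with $E$,
and let $f_j(w)=|G_j(w),E(w)|$. Along a subsequence,
$\gamma_jG_j(\cdot+q_j)$ converges to a flat $G$ through $x$ which is
$v^*$-aligned with $E_0$. Let $f(w)=|G(w),E_0(w)|$.

By Lemma~\ref{lem:flat} there are $t_1,t_2>0$ such that $f<R$ on the closed
$k$-ball around $t_1v^*$, and $f(t_2(v^*+\delta u))>f(0)+1$. For large $j$, the
same inequalities hold for $f_j(\cdot+q_j)$ with $v_j$ in place of $v^*$. Since
$f_j$ is non-increasing along $v_j$ and $q_j+|q_j|v_j=0$, we get $f_j\leq R$ on
the $k$-ball around $0$. By convexity,
\[f_j(\delta|q_j|u)=f_j\big(q_j+|q_j|(v_j+\delta u)\big)\longrightarrow\infty.\]

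Now slide the $k$-ball of $A$ from the origin in the direction $u$, as far as
possible inside $\{f_j\leq R\}$. At the end, its boundary contains a point
$p\in A$ with $f_j(p)=R$ and $|p|\leq\delta|q_j|+k$. For $j$ large, depending on
$k$, the following hold:
\begin{itemize}
\item $f_j\leq R$ on a $k$-ball in $A$ which has $p$ on its boundary;
\item $f_j\leq R$ on the ray $p+\R_+v_j$;
\item $f_j\leq R+\delta$ on the first $k$ units of the segment from $p$ to
$q_j$, because $f_j$ is convex and $f_j(q_j)$ stays bounded.
\end{itemize}
The direction of this segment is within $O(\delta)$ of $-v$.

Fix such $j$ and $p$ for every $k$, translate $E$ and $G_j$ by $p$, and take a
limit as $k\to\infty$. The limit function equals $R$ at $0$. It is at most $R$
on $\R v$ and on a half-space of $A$ bounded by a linear hyperplane $A'$. By
convexity it is bounded on $A'+\R v$.
\end{proof}

\subsection{Rigidity}
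\begin{proof}[Proof of the Main Theorem]
Fix $E_0\in\H$. By Proposition~\ref{prop:rigid} it suffices to show that $E_0$
has an incompressible segment. Suppose that it has none. By
Lemma~\ref{lem:ball} with $B=0$, some flat in $\H$ has a wall.

Let $m\leq n-1$ be maximal such that some $E\in\H$ has walls
$W_i=\nu_i^\perp$, $1\leq i\leq m$, with linearly independent normals. Put
$A=\bigcap W_i\neq0$. Let $\mathcal Z$ be the set of unit vectors whose angle
with each $\nu_i$ is a rational multiple of $\pi$. Only countably many of them
lie in any given subspace of dimension at most $m+1$ containing $A^\perp$. So we
can choose a unit vector $v$ which is orthogonal to no element of
\[\mathcal Z_0=\begin{cases}
\mathcal Z\cap A^\perp&\text{if }m<n-1,\\
\mathcal Z&\text{if }m=n-1.
\end{cases}\]
By Proposition~\ref{prop:angle} we have $\nu_i\in\mathcal Z_0$, so $v$ lies in
no $W_i$.

Lemma~\ref{lem:cross} provides $E'\in\H$ and a singular subspace $B=A'+\R v$ of
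codimension $m$. Since $E'$ is a limit along $A$, the $W_i$ are walls of $E'$.
We claim that $E'$ has a wall $\nu^\perp$ containing $B$.

If $m=1$, then $B$ is such a wall. Let $m\geq2$ and take
$x\in P_{E'}(B)\setminus P(E')$. Let $\Sigma$ be the closed set of points near
which $h^{E'}_x$ is not affine. Since $h_x$ is not linear and
$\R^n\setminus B$ is connected, $\Sigma\setminus B$ is non-empty.

For $z\in\Sigma\setminus B$, take $\nu$ and $p_j$ from Lemma~\ref{lem:ball}.
Given $i$, choose $b_j\in\R v\subset B$ with $p_j+b_j\in W_i$. The resulting
limit flat has both $W_i$ and $\nu^\perp$ as walls. As $\nu$ does not depend on
$i$, Proposition~\ref{prop:angle} gives $\nu\in\mathcal Z\cap B^\perp$. This set
is countable, because $B^\perp$ lies in the $(m+1)$-dimensional space
$A'^\perp$.

So $\Sigma\setminus B$ is covered by countably many hyperplanes containing $B$.
By Baire's theorem there is an open ball $O$, centered at a point of $\Sigma$,
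such that $\Sigma\cap O$ lies in one of them, say $\nu^\perp$. Then $h_x$ is
given by two different affine functions on the two halves of $O$. So it is
differentiable at no point of $O\cap\nu^\perp$. By Lemma~\ref{lem:edge},
$\nu^\perp$ is a wall of $E'$, as claimed.

By Proposition~\ref{prop:angle}, $\nu\in\mathcal Z$. Since $\nu\perp v$, we have
$\nu\notin\mathcal Z_0$. Hence $m<n-1$, and $\nu$ is independent of
$\nu_1,\dots,\nu_m$. This contradicts the maximality of $m$.
\end{proof}

\subsection{Manifolds}
For Theorem B we replace walls by a connectedness argument, in the spirit of
the angle lemma of \cite{EH}. A CAT(0) manifold is locally compact and
geodesically complete \cite[II.5.12]{BH}. The following observation goes back to
P.~Thurston \cite{Th}.

\begin{lem}\label{lem:conn}
If $X$ is a manifold, then the lines asymptotic to a given point $\xi$ with
$c(0)=x$ form a connected set.
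\end{lem}

\begin{proof}
Let $z\neq x$ lie on the ray $x\xi$. Let $S$ be the closed set of points $y$
such that the segment $yz$ contains $x$. It is the union of the backward halves
of our lines. Its complement is star-shaped about $z$, hence contractible. By
Alexander duality, $\check H^1_c(S)=0$, so the connected set $S$ has only one
end. If the compact set of lines split into two non-empty closed parts, then
their backward halves would be disjoint outside a large ball, and $S$ would have
at least two ends.
\end{proof}

\begin{proof}[Proof of Theorem B]
By \cite[Main Theorem]{OR}, the duality condition gives a number $n$ and a dense
$G_\delta$ set of lines whose parallel sets are $n$-flats. Our assumption forces
$n\geq2$, and by passing to limits we see that $X$ has rank at least $n$. The
recurrent lines also form a dense $G_\delta$ set \cite[Corollary III.1.5]{Ba}.
Let $\mathcal A$ be the intersection of the two sets.

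Let $c(t)=F(tv)$ belong to $\mathcal A$, where $F=P(c)$. By recurrence we can
choose $\iota$ with $\iota c=c$, so that $\iota(X)\subset F$. By
Lemma~\ref{lem:iota}, $v$ is generic and $\iota=\iota F\circ\beta_v$. Therefore
$F[v]$ is good, every line asymptotic to it lies in exactly one $n$-flat, and
\begin{equation}\label{eq:conv}
|\Phi^tx,F(\beta_v(x)+tv)|\longrightarrow0\qquad\text{for all }x\in X.
\end{equation}
In particular good points are dense, and Section~\ref{sec:charts} applies.

The Morse $n$-flats form a non-empty Baire space. For a fixed unit vector $v$,
those with $F(\R v)\in\mathcal A$ form a dense $G_\delta$ subset. Indeed, after
a small rotation $v$ is generic for a given Morse flat $F$. Then $F$ is the only
$n$-flat containing $F(\R v)$, so the flats of approximating lines from
$\mathcal A$ converge to $F$. We may thus fix $F$ such that
$F(\R v)\in\mathcal A$ for all $v$ in a countable dense set $D$ of unit vectors.

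Fix $v\in D$. By \eqref{eq:conv} and compactness there are $T>0$ and
$0<\epsilon\leq1/(8T)$ with the following property. If $v''$ is a unit vector
with $|v''-v|\leq2\epsilon$, and $G$ is $v''$-aligned with $F$ and satisfies
$|G(0),F(0)|=1$, then $|G(Tv''),F(Tv'')|<\frac12$.

Choose $v'\in D$ with $0<|v'-v|<\epsilon$. By recurrence there are
$t_j\to\infty$ such that the flats $F(\cdot+t_jv')$ have a limit $F\circ L$,
where $L\in O(n)$ fixes $v'$. Note that $|Lv-v|\leq2\epsilon$. Hence, for large
$j$, every flat $G$ with $\beta_v\circ G=\id$ has the following property, where
$f(w)=|G(w),F(w)|$: if $f(t_jv')=1$, then $f(t_jv'+Tv)<\frac12$. In that case
$f(t_jv'+Tv')\leq\frac34$, so $f(0)\geq t_j/(4T)$ by convexity.

Let $x\in X$. The lines $c$ asymptotic to $F[v]$ with $c(0)$ on the segment from
$F(0)$ to $x$ form a compact set, which is connected by Lemma~\ref{lem:conn}.
Each lies in a unique flat $G_c$ with $\beta_v\circ G_c=\id$. This flat depends
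continuously on $c$, and its function $f_c$ satisfies $f_c(0)\leq2\,|x,F(0)|$.
So for large $j$ the continuous function $c\mapsto f_c(t_jv')$ omits the value
$1$. It vanishes at $c=F(\R v)$, so it is less than $1$ throughout.

For a line $c$ through $x$, the function $f_c$ is therefore bounded along both
$v$ and $v'$. By Lemma~\ref{lem:sector}, $h_x$ is affine on $[v,v']$. As $x$ was
arbitrary, this segment is incompressible, and Proposition~\ref{prop:rigid}
completes the proof.
\end{proof}

\begin{thebibliography}{HKS22}

\bibitem[Bal85]{B85} W.~Ballmann, \emph{Nonpositively curved manifolds of higher
rank}, Ann. of Math. 122 (1985), 597--609.

\bibitem[Bal95]{Ba} W.~Ballmann, \emph{Lectures on spaces of nonpositive
curvature}, DMV Seminar 25, Birkh\"auser, 1995.

\bibitem[BH99]{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of
non-positive curvature}, Springer, 1999.

\bibitem[BS87]{BS} K.~Burns and R.~Spatzier, \emph{Manifolds of nonpositive
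curvature and their buildings}, Publ. Math. IH\'ES 65 (1987), 35--59.

\bibitem[EH90]{EH} P.~Eberlein and J.~Heber, \emph{A differential geometric
characterization of symmetric spaces of higher rank}, Publ. Math. IH\'ES 71
(1990), 33--44.

\bibitem[GS13]{GS} D.~Guralnik and E.~Swenson, \emph{A `transversal' for minimal
invariant sets in the boundary of a CAT(0) group}, Trans. Amer. Math. Soc. 365
(2013), 3069--3095.

\bibitem[HKS22]{HKS} J.~Huang, B.~Kleiner and S.~Stadler, \emph{Morse quasiflats
I}, J. Reine Angew. Math. 784 (2022), 53--129.

\bibitem[Lee00]{Leeb} B.~Leeb, \emph{A characterization of irreducible symmetric
spaces and Euclidean buildings of higher rank by their asymptotic geometry},
Bonner Math. Schriften 326, 2000.

\bibitem[OR22]{OR} P.~Ontaneda and R.~Ricks, \emph{Intrinsic rank in CAT(0)
spaces}, arXiv:2205.04377.

\bibitem[PS09]{PS} P.~Papasoglu and E.~Swenson, \emph{Boundaries and JSJ
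decompositions of CAT(0)-groups}, Geom. Funct. Anal. 19 (2009), 559--590.

\bibitem[Sta22a]{StI} S.~Stadler, \emph{CAT(0) spaces of higher rank I},
arXiv:2212.07082.

\bibitem[Sta22b]{StII} S.~Stadler, \emph{CAT(0) spaces of higher rank II},
arXiv:2212.07092.

\bibitem[Sta22c]{StIII} S.~Stadler, \emph{Rank rigidity for CAT(0) spaces
without 3-flats}, arXiv:2212.07100.

\bibitem[Sta24]{StS} S.~Stadler, \emph{Rigidity of ideal symmetric sets},
arXiv:2405.16238.

\bibitem[Thu96]{Th} P.~Thurston, \emph{CAT(0) 4-manifolds possessing a single
tame point are Euclidean}, J. Geom. Anal. 6 (1996), 475--494.

\end{thebibliography}
\end{document}
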